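\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=28mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
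\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sh}{Sh}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\textup{\theenumi}}

\title{Integral points on\\ exceptional Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the points of a Shimura variety of type $E_6$ or $E_7$ which are defined over a fixed number field and have good reduction outside a fixed finite set of places. We prove that they are not Zariski dense in any Hodge generic subvariety whose dimension is positive and at most half of that of the Shimura variety, as the Lang--Vojta conjecture predicts. The proof uses no family of motives. On the way, we show that the adjoint Galois representation attached to a point is semisimple, and that its Tate classes are spanned by Hodge classes. As an application, we obtain $11$-dimensional subvarieties of compact Shimura varieties of type $E_7$ which have only finitely many points over every number field.
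\end{abstract}

\section{Introduction}
Let $(G,X)$ be a Shimura datum, $K$ a neat compact open subgroup of $G(\A^\infty)$, and $S$ a connected component of $\Sh_K(G,X)_{\overline{\Q}}$. We call a subset $\Sigma$ of $S(\overline{\Q})$ \emph{integral} if $\Sigma\subset\mathscr{S}(\mathcal{O}_F[1/N])$ for a number field $F$, an integer $N\ge 1$ and a separated model $\mathscr{S}$ of $S$ of finite type over $\mathcal{O}_F[1/N]$. If $S$ is proper, $S(F)$ is integral for every $F$. Since $S$ is hyperbolic, the conjectures of Lang and Vojta predict that every integral subset is finite. This prediction is the subject of this paper.

First suppose that $S$ is a Siegel modular variety. An integral subset is then a collection of polarized abelian varieties over $F$ with good reduction outside $N$, and its finiteness is the Shafarevich conjecture, proved by Faltings \cite{Fal}. Ullmo \cite{Ull} deduced from it the finiteness for Shimura varieties of abelian type. The local meaning of integrality was made intrinsic by Imai and Mieda \cite{IM}. For data of preabelian type, they constructed at each finite place a quasi-compact open subset of the adic space of $S$, whose classical points are those with potentially unramified $\ell$-adic Galois representations. They expect this locus to parametrize motives with potentially good reduction. The points of an integral subset lie in it at all places outside a fixed finite set, so our problem is the Shafarevich conjecture for these expected motives.

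These works rely on abelian varieties. For the exceptional types $E_6$ and $E_7$, no family of motives realizing the automorphic local systems on $S$ is known, and Faltings' theorem does not apply. Our main result concerns these types. A special subvariety of $S$ is called \emph{strict} if it is different from $S$, and an irreducible subvariety is called \emph{Hodge generic} if it lies in no strict special subvariety.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Assume that $G^\ad$ is $\Q$-simple of type $E_6$ or $E_7$. Let $Z$ be a Hodge generic irreducible closed subvariety of $S$ such that
\[
 0<\dim Z\le
 \begin{cases}
 \frac12\dim S&\text{in type $E_6$},\\[2pt]
 \frac59\dim S&\text{in type $E_7$}.
 \end{cases}
\]
Then no integral subset of $Z(\overline{\Q})$ is Zariski dense in $Z$.
\end{thm}

Thus we reach dimension $8$ in the $16$-dimensional Shimura varieties of type $E_6$, and dimension $15$ in the $27$-dimensional ones of type $E_7$. There is no hypothesis on the Galois representations of the points. The theorem gives true finiteness for subvarieties in general position; see Section \ref{subsec:example}. We do not obtain the whole conjecture. Subvarieties of larger dimension, in particular $S$ itself, are out of reach of our method, and we do not treat the data of type $D$ which are not of preabelian type.

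Our starting point is the method of Lawrence and Venkatesh \cite{LV}, which combines $p$-adic period maps with functional transcendence (see also \cite{BKU}). It meets two obstacles. The first is that Faltings' finiteness lemma controls only the semisimplifications of Galois representations. In \cite{LV} this is circumvented, for hypersurfaces, by assuming that the Hodge numbers are widely spread. On a Shimura variety the adjoint Hodge structure has only three Hodge types, so we prove the semisimplicity instead.

\begin{thm}[Theorem \ref{thm:Tate}]\label{thm:Tate-intro}
Let $G$ be adjoint and $\Q$-simple of type $E_6$ or $E_7$, and $x$ a point of $S$ over a number field $F$. For every prime $\ell$, the representation of $\Gal(\overline{\Q}/F)$ on $(\Lie G)\otimes\Q_\ell$ attached to $x$ is semisimple. Its subspace of vectors with open stabilizer is spanned by the Hodge classes at $x$.
\end{thm}

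The proof follows the arguments of Tate and Faltings, with Hecke correspondences in place of isogenies. Over finite fields, this replacement was made by Bakker, Shankar and Tsimerman \cite{BST}. For the Faltings height we substitute a height defined by $p$-adic Hodge theory. This idea is due to Pila, Shankar and Tsimerman \cite{PST}, and is related to Kato's height of motives, whose variation under isogeny was studied by Koshikawa \cite{Kos}.

The second obstacle comes from points with small Galois image. Points with a given Galois representation have their $p$-adic periods in finitely many orbits of the centralizer of a crystalline Frobenius, and these orbits can be open in the flag variety. A computation in $E_6$ and $E_7$, together with Theorem \ref{thm:Tate-intro}, shows that an orbit can be large only at a point which has non-zero Hodge classes and comes from an abelian variety. In that case a theorem of Serre and Wintenberger bounds the discriminant of the lattice of Hodge classes at every point with the same Galois representations. Hence all such points lie on finitely many strict special subvarieties. A bound of this kind for K3 surfaces appears in the work of She \cite{She}.

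The paper is organized as follows. Section \ref{sec:Lie} contains the computation in exceptional Lie algebras. In Section \ref{sec:Sh}, we collect the known results on Shimura varieties that we need, and define the height. In Section \ref{sec:Gal}, we prove Theorem \ref{thm:Tate-intro} and treat the points of abelian type. In Section \ref{sec:int}, we prove Theorem \ref{thm:intro} and give an example.

\bigbreak
\noindent{\bfseries Notation}\quad
We write $\A^\infty$ for the ring of finite adeles of $\Q$. Number fields are subfields of $\overline{\Q}\subset\C$, and $\Gamma_F=\Gal(\overline{\Q}/F)$. For a finite place $v$ of $F$ we fix an embedding of $\overline{\Q}$ into the completed algebraic closure $\C_v$ of $F_v$. The absolute value on $\C_v$ extends the usual $p$-adic one, where $v\mid p$. The cyclotomic character has Hodge--Tate weight $1$. The identity component of an algebraic group $H$ is denoted by $H^\circ$. Superscripts such as $V^H$ denote invariants. In particular, $\fg^{\fa}$ is the centralizer of $\fa$ in a Lie algebra $\fg$.

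\section{Preliminaries on exceptional Lie algebras}\label{sec:Lie}
In this section, $\fg$ is a simple Lie algebra of type $E_6$ or $E_7$ over an algebraically closed field of characteristic $0$. We normalize the invariant form $(\ ,\ )$ so that coroots have square $2$. The \emph{index} of an $\fsl_2$-triple $(e,h,f)$ is $(h,h)/2$. The index of a simple subalgebra is that of the triple attached to one of its long roots.

Let $\mu\in\fg$ be a non-zero minuscule coweight, and $\fg=\fg(-1)\oplus\fg(0)\oplus\fg(1)$ the associated grading. The following table records two invariants and defines integers $b$ and $c$.
\[
\begin{array}{c|cccc}
 &\dim\fg(1)&(\mu,\mu)&b&c\\ \hline
E_6&16&4/3&8&8\\
E_7&27&3/2&10&12
\end{array}
\]

\begin{lem}\label{lem:tables}
\begin{enumerate}
\item\label{item:sl2} Let $(e,h,f)$ be an $\fsl_2$-triple with $e\in\fg(1)$. Its index is $1$, $2$ or $3$, and the $2$-eigenspace of $h$ in $\fg$ has dimension $1$, $b$ or $27$, respectively. The last case occurs only for $E_7$. In that case the centralizer of the triple is a subalgebra $\mathfrak{f}_4$ of index $1$, and the $2$-eigenspace is the sum of its irreducible representations of dimensions $1$ and $26$.
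\item\label{item:sl3-2} Let $\fa\cong\fsl_3$ be a subalgebra of index $2$. The irreducible $\fa$-submodules of $\fg$ have dimension $1$, $3$, $6$ or $8$, and one of the following holds:
\begin{itemize}
\item[\textup{(a)}] $\dim\fg^\fa\le 11$ and $\dim\Hom_\fa(\fa,\fg)\le 4$.
\item[\textup{(b)}] $\fg^\fa$ is the product of a subalgebra $\fg_2$ of type $G_2$ and index $1$ with a center of dimension at most $1$. The space $\Hom_\fa(\fa,\fg)$ is the sum of the irreducible $\fg_2$-modules of dimensions $1$ and $7$, and the center acts trivially on it.
\end{itemize}
\item\label{item:sl3-1} The centralizer of a subalgebra $\fsl_3$ of index $1$ is $\fsl_3\times\fsl_3$ for $E_6$, and $\fsl_6$ for $E_7$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{RRS}, $e$ is conjugate to a sum of root vectors in $\fg(1)$ attached to mutually orthogonal roots. Thus it has type $A_1$, $2A_1$ or $(3A_1)''$. The remaining assertions are read off from the tables of Dynkin \cite{Dyn}; see \cite{Min} for the conjugacy classes. For the reader's convenience we record the branching rules behind \ref{item:sl3-2}. In both cases $\fa$ lies in a subalgebra $\mathfrak{e}_6$. In case (a) we have, as $\fa$-modules,
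\[
 78=2\cdot 8+3\cdot(6+\overline{6}+3+\overline{3})+8\cdot 1,\qquad 27=8+3\cdot(3+\overline{3})+1.
\]
In case (b) we have $78=(8,1)+(8,7)+(1,14)$ and, up to duality, $27=(6,1)+(\overline{3},7)$ as $\fa\times\fg_2$-modules. For $E_7$, use $133=78+27+\overline{27}+1$.
\end{proof}

Let $\fh\subset\fg$ be the Lie algebra of a connected reductive subgroup of the adjoint group of $\fg$, and assume that $\mu\in\fh$. Let $\fh_1$ be the sum of the simple ideals of $\fh$ which do not commute with $\mu$. For a Cartan subalgebra $\ft$ of $\fh$, we put
\[
 z(\fh,\mu)=\dim\fg^\ft-\dim(\fg^\ft\cap\fg^{\fh_1}).
\]
It does not depend on $\ft$. This number will bound the dimension of an orbit of a Frobenius centralizer.

\begin{prop}\label{prop:Lie}
If $z(\fh,\mu)>c$, then the centralizer of $\fg^\fh$ in $\fg$ contains no subalgebra of type $D_4$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:tables} \ref{item:sl3-2}, \ref{item:sl3-1}, it suffices to show that either $z(\fh,\mu)\le c$ or $\fg^\fh$ contains a subalgebra $\fsl_3$ of index $1$ or $2$.

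We take $\ft$ containing $\mu$. For a root $\alpha$ of $\fh_1$, let $e_\alpha\in\fh_1$ be a root vector, and $\fg_\alpha$ the $\alpha$-weight space of $\ft$ in $\fg$. An element of $\fg^\ft$ commuting with $e_\alpha$ is a highest weight vector of weight $0$ for the corresponding $\fsl_2$, so it also commutes with $e_{-\alpha}$. Hence the map $w\mapsto([e_\alpha,w])_\alpha$ on $\fg^\ft$, where $\alpha$ runs through the simple roots of $\fh_1$, has kernel $\fg^\ft\cap\fg^{\fh_1}$. We obtain
\begin{equation}\label{eq:z}
 z(\fh,\mu)\le\sum_{\alpha\text{ simple}}\dim\fg_\alpha.
\end{equation}

The component of $\mu$ in a simple ideal of $\fh_1$ is a non-zero minuscule coweight. Therefore every root $\alpha$ of $\fh_1$ is conjugate under the Weyl group to one with value $1$ on $\mu$, and Lemma \ref{lem:tables} \ref{item:sl2} applies to its triple. We call the index of this triple the index of $\alpha$. The space $\fg_\alpha$ lies in the $2$-eigenspace of $\alpha^\vee$, so it is a line if $\alpha$ has index $1$. If all roots of $\fh_1$ have index $1$, then \eqref{eq:z} gives $z(\fh,\mu)\le 7<c$. From now on we assume that some root has index at least $2$.

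The component of $\mu$ in a simple ideal of index $i$ has square $im$. Here $m=k(n+1-k)/(n+1)$ with $1\le k\le n$ for $A_n$, $m=1$ for $B_n$, $m=n/2$ for $C_n$, and $m\ge1$ for the types $D$ and $E$. The sum of these squares is at most $(\mu,\mu)$, since the central component of $\mu$ is a rational cocharacter. This leaves the following three cases.

\medskip\noindent
\emph{Case A: $\fh_1=\mathfrak{so}_{2n+1}$ with $n\ge1$ and short roots of index $2$, or $\fg$ is of type $E_7$ and $\fh_1$ is the product of such an algebra with $\fsl_2$ of index $1$.}
All simple roots have index $1$, except the short simple root $\alpha$. There are $2n-2$ roots of $\mathfrak{so}_{2n+1}$ other than $\alpha$ which take the value $2$ on $\alpha^\vee$. Hence $\dim\fg_\alpha\le b-(2n-2)$. The right hand side of \eqref{eq:z} is at most $9-n$ for $E_6$ and at most $12-n$ for $E_7$. Thus $z(\fh,\mu)\le c$.

\medskip\noindent
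\emph{Case B: $\fg$ is of type $E_7$ and $\fh_1=\fsl_2$ has index $3$.}
Write $\fh=\fh_1\times\fh'$ with $\fh'\subset\mathfrak{f}_4$, and extend $\ft'=\ft\cap\fh'$ to a Cartan subalgebra of $\mathfrak{f}_4$. The roots of $\mathfrak{f}_4$ vanishing on $\ft'$ form a Levi subsystem $R$. By Lemma \ref{lem:tables} \ref{item:sl2}, $\dim\fg_\alpha-3$ is the number of short roots in $R$. Unless $R$ is of type $C_3$ or $F_4$, this number is at most $6$, and $z(\fh,\mu)\le9$.

Suppose that $R$ is of type $C_3$ or $F_4$. Then $\ft'$ lies on the line spanned by the coroot $\theta^\vee$ of a long root. So $\fh'$ is contained in this line, or is spanned by an $\fsl_2$-triple whose semisimple element is $\theta^\vee$ or $2\theta^\vee$. Such a triple is determined up to conjugacy by its semisimple element, and both possibilities occur in the subalgebra $\fsl_3\subset\mathfrak{f}_4$ of index $1$. Hence $\fh'$ lies in a conjugate of this subalgebra. Its centralizer in $\mathfrak{f}_4$ is $\fsl_3$ of index $2$, which is therefore contained in $\fg^\fh$.

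\medskip\noindent
\emph{Case C: $\fh_1=\fsl_3$ has index $2$, or $\fg$ is of type $E_7$ and $\fh_1$ is $\fsl_4$ of index $2$ or $\mathfrak{sp}_6$ of index $1$.}
Two adjacent simple roots of $\fh_1$ generate a subalgebra $\fa\cong\fsl_3$ of index $2$. There is at most one other simple root $\gamma$. It has index $1$ or is conjugate to a root $\alpha$ of $\fa$, so $\dim\fg_\gamma\le\dim\fg_\alpha$. If $\dim\fg_\alpha\le4$, then \eqref{eq:z} gives $z(\fh,\mu)\le c$.

Suppose that $\dim\fg_\alpha>4$, and put $\ft'=\ft\cap\fg^\fa$. The $\fa$-modules of dimensions $3$ and $6$ have no weight in the root lattice, so $\fg_\alpha\cong\Hom_\fa(\fa,\fg)^{\ft'}$. Hence we are in case (b) of Lemma \ref{lem:tables} \ref{item:sl3-2}. A non-zero semisimple element of $\fg_2$ has a kernel of dimension at most $3$ on the $7$-dimensional module. Therefore $\ft'$ is central in $\fg^\fa$, and $\ft$ commutes with $\fg_2$. A simple ideal of $\fh$ other than $\fh_1$ would lie in $\fg_2$ and meet $\ft'$, so there is none.

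It follows that $\fg_2\cap\fg^\fh$ is $\fg_2$ if $\gamma$ does not exist, and is the stabilizer of $e_\gamma$ in $\fg_2$ otherwise. It is reductive, being an ideal of the reductive algebra $\fg^\fh$. As $\dim\fg_\gamma\le8$, it is the stabilizer of a vector in the $7$-dimensional module, and by reductivity this vector is zero or non-isotropic. Hence $\fg^\fh$ contains the subalgebra $\fsl_3\subset\fg_2$ of index $1$. This completes the proof.
\end{proof}

\section{Shimura varieties}\label{sec:Sh}
\subsection{Galois representations attached to points}
In Sections \ref{sec:Sh} and \ref{sec:Gal}, $(G,X)$ is a Shimura datum with $G$ adjoint, and $K=\prod_\ell K_\ell$ is neat. We write $\Sh_K$ for the canonical model and put $\Sh=\varprojlim_K\Sh_K$. Then $\Sh(\C)=G(\Q)\backslash X\times G(\A^\infty)$, and $\Sh\to\Sh_K$ is a $K$-torsor.

Put $V=\Lie G$. We fix a lattice $\Lambda\subset V$ on which the Killing form is integral and such that $\widehat{\Lambda}=\Lambda\otimes\widehat{\Z}$ is stable under $K$. It defines a polarized variation of Hodge structure of type $\{(-1,1),(0,0),(1,-1)\}$ on $\Sh_K(\C)$, and a $\Q_\ell$-local system $\mathcal{V}_\ell$ on $\Sh_K$ for each prime $\ell$.

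Let $x\in\Sh_K(F)$ for a number field $F$, and take a lift $\widetilde{x}=[h,a]\in\Sh(\overline{\Q})$. We define $\rho_{\widetilde{x}}\colon\Gamma_F\to K$ by $\sigma(\widetilde{x})=\widetilde{x}\rho_{\widetilde{x}}(\sigma)$. The Hodge structure at $x$ is the lattice $\Lambda_x=V\cap\Ad(a)\widehat{\Lambda}$ with the homomorphism $h$. The stalk $V_{x,\ell}$ of $\mathcal{V}_\ell$ is $\Lambda_x\otimes\Q_\ell$, on which $\Gamma_F$ acts through $a\rho_{\widetilde{x}}a^{-1}$. Let $H_{x,\ell}\subset G_{\Q_\ell}$ be the Zariski closure of the image of $\Gamma_F$.

We write $M_x\subset G$ for the Mumford--Tate group of $h$, and $I_x$ for its centralizer. The space of Hodge classes at $x$ is $V^{M_x}=\Lie I_x$, and the stabilizer of $h$ in $G(\Q)$ is $I_x(\Q)$. By the functoriality of canonical models, $H_{x,\ell}^\circ$ is contained in $M_{x,\Q_\ell}$ (see \cite[\S2]{UY}).

\subsection{Compatible systems}
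We say that an $\ell$-adic representation of $\Gamma_F$ is \emph{pure of weight $0$} if, at almost all places, it is unramified and its Frobenius eigenvalues are algebraic numbers all of whose complex absolute values are $1$.

The following theorem combines results of Klevdal--Patrikis \cite{KP}, Esnault--Groechenig \cite[Appendix]{PST}, Huryn--Kedlaya--Klevdal--Patrikis \cite[Theorem 1.1, Remark 1.3]{HKKP} and Diao--Lan--Liu--Zhu \cite[Theorem 5.3.1]{DLLZ}.

\begin{thm}\label{thm:known}
Assume that $G$ is $\Q$-simple of type $E_6$ or $E_7$. Let $S$ be a geometrically connected component of $\Sh_K$, defined over a number field $F$. There exist an integer $N\ge1$ and a smooth model $\mathscr{S}$ of $S$ over $\mathcal{O}_F[1/N]$ satisfying the following for every place $v$ of $F$ above a prime $p\nmid N$.
\begin{enumerate}
\item\label{item:l-adic} The local system $\mathcal{V}_\ell$ extends to $\mathscr{S}[1/\ell]$. At each closed point of $\mathscr{S}$ above $v$, its Frobenius characteristic polynomial has rational coefficients and is independent of $\ell\ne p$.
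\item\label{item:cris} The local system $\mathcal{V}_p$ is crystalline on the rigid generic fiber of the $v$-adic completion of $\mathscr{S}$. The linearized Frobenius of the associated $F$-isocrystal at a closed point has the characteristic polynomial in \ref{item:l-adic}.
\item\label{item:RH} For an isomorphism $\iota\colon\overline{\Q}_p\cong\C$ such that $\iota^{-1}\vert_F$ induces $v$, the base change by $\iota$ of the algebraic filtered connection $D_{\mathrm{dR}}(\mathcal{V}_p)$ is the filtered connection of the variation of Hodge structure $V$, compatibly with Lie brackets.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:pure}
In this situation, $V_{x,\ell}$ is pure of weight $0$ for every $x\in S(F)$ and every $\ell$.
\end{lem}

\begin{proof}
After enlarging $N$, $\mathscr{S}$ is the complement of a relative normal crossings divisor in a smooth projective scheme. The sheaf $\mathcal{V}_\ell$ is tame along this divisor, so its geometric monodromy on a fiber of characteristic $p\neq\ell$ is the same as in characteristic $0$, hence Zariski dense in $G$. Its irreducible constituents over $\overline{\Q}_\ell$ therefore correspond to the simple factors of $V\otimes\overline{\Q}_\ell$, and have trivial determinant. They are pure by Theorem \ref{thm:known} \ref{item:l-adic} and \cite[Th\'eor\`eme 1.5.1]{WeilII}, so their weight is $0$.
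\end{proof}

\subsection{Heights}\label{subsec:height}
We return to an arbitrary adjoint datum. Let $\Sh_K^{\mathrm{tor}}$ be a smooth projective toroidal compactification with normal crossings boundary, and $\mathcal{T}$ its logarithmic tangent bundle. We recall the following facts.

First, $\det\mathcal{T}^\vee$ is the pull-back of an ample line bundle on the minimal compactification, and a $G(\R)$-invariant metric on it has logarithmic singularities along the boundary \cite[Theorem 3.1, Proposition 3.4]{Mum}. This metric is preserved by the Hecke action. The same holds at every archimedean place, since a conjugate of a Shimura variety is again a Shimura variety.

Next, let $v$ be a place of $F$ above an arbitrary prime $q$. On the pro-Kummer-\'etale site of $\Sh_K^{\mathrm{tor}}$ over a finite extension of $F_v$, the first step of the Hodge--Tate filtration gives an embedding
\[
 \mathcal{T}\otimes\widehat{\mathcal{O}}(1)\hookrightarrow\mathcal{V}_q\otimes\widehat{\mathcal{O}}
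\]
with locally free cokernel. Over $\Sh_K$ it is equivariant for the Hecke action. See \cite[Theorem 5.3.1]{DLLZ} and \cite[Theorem 4.2.1]{RC}; we have used the Kodaira--Spencer isomorphism to identify the source. Fix a basis of $\Z_q(1)$. For $\widetilde{y}\in\Sh(\overline{\Q})$ above $y\in\Sh_K(F)$, we get an injection
\[
 \theta_{\widetilde{y},v}\colon\mathcal{T}_y\otimes_F\C_v\hookrightarrow V\otimes_\Q\C_v.
\]
Its image is the Hodge--Tate summand of weight $1$ for the $q$-component of $\rho_{\widetilde{y}}$, whose weights at $v$ are $-1$, $0$ and $1$. For $g\in G(\A^\infty)$, the Hecke action identifies the tangent spaces at $\widetilde{y}$ and $\widetilde{y}g$, and we have
\begin{equation}\label{eq:theta}
 \theta_{\widetilde{y}g,v}=\Ad(g_q)^{-1}\circ\theta_{\widetilde{y},v}.
\end{equation}

The lattice $\Lambda$ gives norms $\lVert\ \rVert$ on the exterior powers of $V\otimes\C_v$. By pulling back, we obtain a norm on $\det\mathcal{T}_y\otimes\C_v$, which is independent of $\widetilde{y}$. We call it the Hodge--Tate norm. Since the embedding above is defined over the quasi-compact space $\Sh_K^{\mathrm{tor}}$, the ratio of this norm to the norm given by any integral model of $\det\mathcal{T}$ is bounded above and below, uniformly in $y$.

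\begin{defn}
Take $N\ge1$ such that $\Sh_K^{\mathrm{tor}}$ extends to a smooth projective scheme over $\mathcal{O}_F[1/N]$ with a relative normal crossings boundary. Let $\lVert\ \rVert_v$ be the invariant metric on $\det\mathcal{T}$ if $v\mid\infty$, the Hodge--Tate norm if $v\mid N$, and the norm given by this model otherwise. For $y\in\Sh_K(F)$ and a basis $\xi$ of $\det\mathcal{T}_y$, we put
\[
 \Ht_N(y)=\sum_v d_v\log\lVert\xi\rVert_v,
\]
where $d_v$ is the local degree of $F$ at $v$.
\end{defn}

\begin{lem}\label{lem:Northcott}
A subset of $\Sh_K(F)$ on which $\Ht_N$ is bounded is finite.
\end{lem}

\begin{proof}
Up to a bounded function, $\Ht_N$ is the height for an ample line bundle on the minimal compactification with archimedean metrics having logarithmic singularities along the boundary. Faltings' argument in \cite[\S3]{Fal} applies: a Weil height $\mathrm{h}\ge 2$ for this line bundle satisfies $\mathrm{h}\le\Ht_N+O(\log\mathrm{h})$ on $\Sh_K(F)$, and Northcott's theorem gives the claim.
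\end{proof}

\section{Galois representations over number fields}\label{sec:Gal}
\subsection{Semisimplicity and Tate classes}
By Lemma \ref{lem:pure}, the following theorem contains Theorem \ref{thm:Tate-intro}.

\begin{thm}\label{thm:Tate}
Let $G$ be adjoint, $x\in\Sh_K(F)$, and $\ell$ a prime such that $V_{x,\ell}$ is pure of weight $0$.
\begin{enumerate}
\item\label{item:ss} The group $H_{x,\ell}^\circ$ is reductive. In particular, $V_{x,\ell}$ is semisimple.
\item\label{item:inv} We have $(V\otimes\Q_\ell)^{H_{x,\ell}^\circ}=V^{M_x}\otimes\Q_\ell$.
\end{enumerate}
\end{thm}

The statement does not change if we enlarge $F$, shrink $K$, or translate $\widetilde{x}$ by $G(\A^\infty)$. Thus we assume that $\widetilde{x}=[h,1]$ and that $H=H_{x,\ell}$ is connected. Let $\rho\colon\Gamma_F\to K_\ell$ be the $\ell$-component of $\rho_{\widetilde{x}}$. We call $g\in G(\Q_\ell)$ \emph{admissible} if $g^{-1}\rho(\Gamma_F)g\subset K_\ell$. In this case the image $x_g$ of $\widetilde{x}g$ in $\Sh_K$ is $F$-rational, and the $\ell$-component of $\rho_{\widetilde{x}g}$ is $g^{-1}\rho g$.

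For $v\mid\ell$, let $\fn_v\subset V\otimes\C_v$ be the image of $\theta_{\widetilde{x},v}$, and $\xi_v$ a basis of $\det\fn_v$.

\begin{lem}\label{lem:variation}
For sufficiently divisible $N$, every admissible $g$ satisfies
\[
 \Ht_N(x_g)-\Ht_N(x)=\sum_{v\mid\ell}d_v\log\frac{\lVert\Ad(g)^{-1}\xi_v\rVert}{\lVert\xi_v\rVert}.
\]
\end{lem}

\begin{proof}
As a monoid, $G(\Q_\ell)$ is generated by $K_\ell$ and finitely many elements $g_1,\ldots,g_m$. Take $N$ divisible by $\ell$ such that $x$ is integral outside $N$, and the Hecke correspondences attached to the $g_i$ extend to finite \'etale correspondences on the model of $\Sh_K$ over $\mathcal{O}_F[1/N]$.

The image of $\widetilde{x}$ at level $K\cap gKg^{-1}$ is $F$-rational, so the Hecke action gives an $F$-linear isomorphism $\det\mathcal{T}_x\cong\det\mathcal{T}_{x_g}$. It is an isometry at the archimedean places. It is an isometry at a finite place $v\nmid N$, because over $\overline{\Q}$ it is a composite of isomorphisms induced by the above \'etale correspondences at integral points. At the places dividing $N$ we apply \eqref{eq:theta}, and only those above $\ell$ contribute.
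\end{proof}

We fix such an $N$. For a cocharacter $\lambda$ of $G_{\Q_\ell}$, let $P(\lambda)$ be the parabolic subgroup of those $g$ for which $\lim_{t\to0}\lambda(t)g\lambda(t)^{-1}$ exists.

\begin{lem}\label{lem:bounded}
Assume that $H\subset P(\lambda)$, and that $g_n=\lambda(\ell^{-n})$ is admissible for every $n\ge0$. Then the sequence $\Ht_N(x_{g_n})$ is bounded.
\end{lem}

\begin{proof}
Let $V_{\ge j}\subset V\otimes\Q_\ell$ be the sum of the weight spaces of $\lambda$ with weight at least $j$. These form a $\Gamma_F$-stable filtration, with graded pieces $\gr_j$. For $v\mid\ell$, let $n_v^{\pm}(j)$ be the multiplicity of the Hodge--Tate weight $\pm1$ in $\gr_j$. The induced filtration on $\fn_v$ has graded pieces of dimensions $n_v^+(j)$. Therefore the lowest weight of $\lambda$ which occurs in $\xi_v$ is $w_v=\sum_jjn_v^+(j)$, and
\[
 \log\lVert\Ad(g_n)^{-1}\xi_v\rVert=-nw_v\log\ell+O(1).
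\]
By Lemma \ref{lem:variation}, it suffices to show that $\sum_{v\mid\ell}d_vw_v=0$.

The Killing form identifies $\gr_{-j}$ with the dual of $\gr_j$. Hence $w_v=\sum_{j>0}jk_v(j)$, where $k_v(j)=n_v^+(j)-n_v^-(j)$ is the Hodge--Tate weight at $v$ of the character $\det\gr_j\colon\Gamma_F\to\Q_\ell^\times$. Compose this character with the transfer $\Gamma_\Q^{\mathrm{ab}}\to\Gamma_F^{\mathrm{ab}}$. By class field theory, the result is, up to a character of finite order, the cyclotomic character raised to the power $\sum_{v\mid\ell}d_vk_v(j)$. On the other hand, it is pure of weight $0$, because $\det\gr_j$ is. So this exponent vanishes for every $j$, as desired.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Tate}]
We prove \ref{item:ss}. Suppose that the unipotent radical of $H$ is non-trivial. By \cite{BT}, there exists $\lambda$ such that $H\subset P(\lambda)$ and the unipotent radical of $H$ lies in that of $P(\lambda)$. The map $(t,g)\mapsto\lambda(t)g\lambda(t)^{-1}$ extends to a morphism $\A^1\times P(\lambda)\to P(\lambda)$. Hence, after enlarging $F$, all $g_n=\lambda(\ell^{-n})$ with $n\ge0$ are admissible. The homomorphisms $g_n^{-1}\rho g_n$ converge to the projection $\rho_\infty$ of $\rho$ to the Levi subgroup.

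By Lemmas \ref{lem:bounded} and \ref{lem:Northcott}, infinitely many of the points $x_{g_n}$ coincide. The corresponding homomorphisms $g_n^{-1}\rho g_n$ are conjugate under the compact group $K_\ell$. Therefore $\rho_\infty$ is conjugate to $\rho$ under $G(\Q_\ell)$. This is impossible, since the Zariski closure of the image of $\rho_\infty$ has smaller dimension than $H$.

Next we prove \ref{item:inv}. Let $C$ be the identity component of the centralizer of $H$ in $G_{\Q_\ell}$, which is reductive by \ref{item:ss}. Since $H\subset M_{x,\Q_\ell}$, it suffices to show that $C$ acts trivially on $\Lie M_x$.

Every $g\in C(\Q_\ell)$ is admissible and preserves each $\fn_v$. By Lemma \ref{lem:variation}, the map $g\mapsto\Ht_N(x_g)-\Ht_N(x)$ is a continuous homomorphism $C(\Q_\ell)\to\R$. It vanishes on split tori by Lemma \ref{lem:bounded}. By the Cartan decomposition it is bounded, hence zero. So there are only finitely many points $x_g$ with $g\in C(\Q_\ell)$. An equality $x_g=x_{g'}$ means that $g\in I_x(\Q)g'K$. Therefore $C(\Q_\ell)\subset I_x(\Q_\ell)B$ for a compact subset $B$ of $G(\Q_\ell)$. As $I_x$ fixes $\Lie M_x$, we obtain:
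\begin{itemize}
\item[$(*)$] every element of $\Lie M_x$ has a bounded orbit under $C(\Q_\ell)$.
\end{itemize}

Choose a totally real field $L$ and a place $w\mid\ell$ of $L$ such that $C$ splits over $L_w$. The diagonal embedding of $G$ into $G'=\Res_{L/\Q}G_L$ is a morphism of adjoint Shimura data. The image of $\widetilde{x}$ has the same groups $M_x$ and $H$. Its adjoint representation $V_{x,\ell}\otimes_\Q L$ is pure of weight $0$, and the group $C(\Q_\ell)$ is replaced by $C(L\otimes\Q_\ell)$. By applying $(*)$ to this point, we see that every element of $\Lie M_x$ has a bounded orbit under $C(L_w)$. The split group $C_{L_w}$ is generated by subgroups isomorphic to $\mathbb{G}_m$ or $\mathbb{G}_a$, and a bounded orbit of such a group is a point. This concludes the proof.
\end{proof}

\subsection{Points of abelian type}
In this subsection, $G$ is $\Q$-simple of type $E_6$ or $E_7$. We consider a point $x\in\Sh_K(F)$ satisfying the following conditions:
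\begin{itemize}
\item $H_{x,\ell}$ is connected for every $\ell$.
\item Every simple factor of $M^\ad_{x,\C}$ is of type $A$, $B$ or $C$.
\end{itemize}
Let $V'_{x,\ell}$ be the sum of the non-trivial irreducible subrepresentations of $V_{x,\ell}$.

\begin{lem}\label{lem:mod-l}
For almost all $\ell$, the trivial representation is not a composition factor of the reduction modulo $\ell$ of $V'_{x,\ell}$.
\end{lem}

\begin{proof}
We may enlarge $F$. First we attach an abelian variety to $x=[h,a]$. By \cite[Proposition 2.3.10]{Del}, there is a Shimura datum $(M_1,X_1)$ of Hodge type with simply connected derived group, whose adjoint datum is that defined by $(M_x^\ad,h^\ad)$. By real approximation we may assume that $h^\ad$ lifts to $h_1\in X_1$. It defines a complex abelian variety $A_1$. Let $M_2\subset M_x\times M_1$ be the Mumford--Tate group of $(h,h_1)$. Then $M_2^\der\cong M_1^\der$, so $M_2$ embeds into $M_1\times M_2/M_2^\der$. The torus $M_2/M_2^\der$ is the Mumford--Tate group of a polarizable Hodge structure of CM type, hence a quotient of that of a CM abelian variety $A_2$.

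Put $A=A_1\times A_2$. Its Mumford--Tate group $M_A$ maps onto $M_2$, hence onto $M_x$, compatibly with Hodge structures, and $M_A^\ad\cong M_x^\ad$. The induced morphism of Shimura varieties has finite fibers. So, after enlarging $F$, the variety $A$ is defined over $F$, and the action of $\Gamma_F$ on $V_{x,\ell}$ is obtained from that on $T_\ell A$ through $M_A\to M_x$, for all $\ell$.

Let $\mathcal{G}_\ell$ be the Zariski closure of the image of $\Gamma_F$ in the group scheme $\GL(T_\ell A)$. We may assume that its generic fiber is connected for all $\ell$. By a theorem of Serre and Wintenberger, for large $\ell$ the group scheme $\mathcal{G}_\ell$ is reductive, and the image $\Delta_\ell$ of $\Gamma_F$ in $\mathcal{G}_\ell(\F_\ell)$ has index bounded independently of $\ell$ (see \cite[Theorem 1.2]{Zyw}). Moreover, the central torus of its generic fiber is the base change of the central torus $T$ of $M_A$ \cite[Corollary 2.11]{UY}.

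For large $\ell$, the lattice $\Lambda_x\otimes\Z_\ell$ is a representation of $\mathcal{G}_\ell$. Its highest weights lie in the lowest alcove, since $\dim V$ and $\dim A$ are fixed. So the irreducible constituents of $V'_{x,\ell}\otimes\overline{\Q}_\ell$ reduce to non-trivial irreducible representations $W$ of $\mathcal{G}_{\ell,\overline{\F}_\ell}$ \cite[II.5.6]{Jan}. If $\dim W>1$, then by Steinberg's theorem \cite[\S13]{Ste} $W$ is irreducible under the subgroup of $\mathcal{G}_\ell(\F_\ell)$ generated by the elements of order $\ell$. This subgroup lies in $\Delta_\ell$ for large $\ell$. If $\dim W=1$, then $T$ acts on $W$ by one of its finitely many non-zero weights in $V$. For large $\ell$, such a weight is non-trivial on every subgroup of $T(\F_\ell)$ of bounded index. In both cases $W$ has no trivial composition factor as a representation of $\Delta_\ell$.
\end{proof}

\begin{prop}\label{prop:abelian}
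Assume in addition that $V^{M_x}\ne0$. Then the points $y\in\Sh_K(F)$ satisfying $V_{y,\ell}\cong V_{x,\ell}$ for all $\ell$ lie on finitely many strict special subvarieties.
\end{prop}

\begin{proof}
Let $y$ be such a point. Put $\Lambda_y^0=\Lambda_y\cap V^{M_y}$, and let $\Lambda'_y$ be its orthogonal complement in $\Lambda_y$ for the Killing form. The group $H_{y,\ell}\cong H_{x,\ell}$ is connected. Hence Theorem \ref{thm:Tate} shows that $\Lambda_y^0\otimes\Q_\ell=V_{y,\ell}^{\Gamma_F}\ne0$ and $\Lambda'_y\otimes\Q_\ell\cong V'_{x,\ell}$.

We bound the order of the finite group $Q_y=\Lambda_y/(\Lambda_y^0\oplus\Lambda'_y)$. It is a quotient of each of the two orthogonal projections of $\Lambda_y$. So $\Gamma_F$ acts trivially on $Q_y\otimes\Z_\ell$, and this module is a quotient of a stable lattice in $V'_{x,\ell}$. By Lemma \ref{lem:mod-l} and the Brauer--Nesbitt theorem, it vanishes for $\ell$ outside a finite set which depends only on $x$. For each remaining $\ell$, the semisimplicity of $V'_{x,\ell}$ gives an element of $\Z_\ell[\Gamma_F]$ which kills $V'_{x,\ell}$ and has non-zero augmentation. This augmentation kills $Q_y\otimes\Z_\ell$. Thus $\#Q_y$ is bounded independently of $y$.

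The product of the discriminants of $\Lambda_y^0$ and $\Lambda'_y$ is $(\#Q_y)^2$ times the discriminant of $\Lambda$, up to sign. So the discriminant of the definite lattice $\Lambda_y^0$ is bounded. By Minkowski's theorem, $\Lambda_y^0$ contains a non-zero vector of bounded norm. By \cite[Theorem 1.1]{CDK}, the points carrying a non-zero integral Hodge class of bounded norm form a finite union of special subvarieties. They are strict because $V^G=0$.
\end{proof}

\section{Integral points}\label{sec:int}
\subsection{Non-density of integral points}
Let $(G,X)$ be a Shimura datum such that $G^\ad$ is $\Q$-simple of type $E_6$ or $E_7$. Let $K$ be neat, and $S$ a connected component of $\Sh_K(G,X)_{\overline{\Q}}$. We write $s$ for the number of non-compact simple factors of $G^\ad_\R$, and let $c$ be as in Section \ref{sec:Lie}. Then $\dim S-cs$ equals $8s=\frac12\dim S$ in type $E_6$, and $15s=\frac59\dim S$ in type $E_7$.

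\begin{thm}\label{thm:main}
Let $Z$ be a Hodge generic irreducible closed subvariety of $S$ with $0<\dim Z\le\dim S-cs$. Then no integral subset of $Z(\overline{\Q})$ is Zariski dense in $Z$.
\end{thm}

The proof is given in Section \ref{subsec:proof}. By applying the theorem to the irreducible components of a Zariski closure, we get the following.

\begin{cor}\label{cor:main}
Let $Z$ be any closed subvariety of $S$ with $\dim Z\le\dim S-cs$, and $\Sigma\subset Z(\overline{\Q})$ an integral subset. Then $\Sigma$ lies in the union of a finite set and finitely many strict special subvarieties. In particular, it contains only finitely many Hodge generic points.
\end{cor}

By the Chevalley--Weil theorem, an integral subset lifts to an integral subset of any finite \'etale cover. Hence we may shrink $K$, and then take the images under the finite morphism to a Shimura variety for $G^\ad$. From now on we assume that $G$ is adjoint and $K=\prod_\ell K_\ell$.

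\subsection{$p$-adic period maps}\label{subsec:period}
Let $F$, $N$ and $\mathscr{S}$ be as in Theorem \ref{thm:known}, with $Z$ defined over $F$. Let $v$ be a place above $p\nmid N$ such that $F_v=\Q_p$, and fix $\iota$ as in Theorem \ref{thm:known} \ref{item:RH}. We fix a point of $\mathscr{S}(\F_p)$. Its lifts to $\mathscr{S}(\Z_p)$ are the $\Q_p$-points of a closed polydisc $\Omega$ inside its residue disc.

Let $D$ be the space of horizontal sections of $D_{\mathrm{dR}}(\mathcal{V}_p)$ on the residue disc, tensored with $\overline{\Q}_p$. It is a Lie algebra isomorphic to $V\otimes\overline{\Q}_p$. We write $G_D$ for its adjoint group and $\varphi\in G_D$ for the crystalline Frobenius. For $y\in\Omega(\Q_p)$ we have an isomorphism
\[
 D_{\mathrm{cris}}(V_{y,p})\otimes\overline{\Q}_p\cong(D,\varphi,\Fil_y)
\]
which respects Lie brackets. The filtrations $\Fil_y$ lie in a flag variety $\Fl$ of $G_D$, which $\iota$ identifies with the compact dual $\check{X}$. They define an analytic map $\per\colon\Omega\to\Fl$. Let $J$ be the centralizer of $\varphi$ in $G_D$.

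\begin{lem}\label{lem:orbits}
The points $\Fil\in\Fl$ for which the filtered vector space with automorphism $(D,\varphi,\Fil)$ lies in a given isomorphism class form finitely many $J$-orbits.
\end{lem}

\begin{proof}
We use the argument of Richardson \cite{Ric}. These points form the intersection of $\Fl$ with an orbit $O$ of the centralizer of $\varphi$ in $\GL(D)$. A tangent vector to $\Fl\cap O$ at $\Fil$ is represented by an element $u\in\Lie G_D$ such that $u=u'+u''$ with $u'\in\End(D)^\varphi$ and $u''\in\Fil^0\End(D)$. A $G_D$-equivariant projector $\End(D)\to\Lie G_D$ commutes with $\varphi$ and preserves the filtration. By applying it, we may take $u'\in\Lie J$. Hence every $J$-orbit in $\Fl\cap O$ is open, and there are finitely many.
\end{proof}

The next lemma is the analogue of \cite[Lemma 9.3]{LV}. We use the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite[Theorem 1.1]{MPT} in the following form. Let $\pi\colon X^+\to S(\C)$ be the uniformization, and let $W\subset\check{X}$ and $Z\subset S_\C$ be irreducible closed subvarieties. If an analytic component of $W\cap\pi^{-1}(Z)$ has dimension greater than $\dim W+\dim Z-\dim S$, then its image lies in a weakly special subvariety different from $S$.

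\begin{lem}\label{lem:AS}
Let $Z$ be Hodge generic of positive dimension, and $W\subset\Fl$ a closed subvariety such that $\dim W+\dim Z\le\dim S$. Then the set of $y\in Z(F)\cap\Omega(\Q_p)$ with $\Fil_y\in W$ is not Zariski dense in $Z$.
\end{lem}

\begin{proof}
Suppose the contrary. Over a finite extension of $\Q_p$, the closed analytic subspace $Y=Z\cap\per^{-1}(W)$ of the affinoid $\Omega$ has finitely many irreducible components, which we may take to be geometrically irreducible. One of them contains a subset of $Z(F)$ which is Zariski dense in $Z$. Take a point $y$ of this subset. By the identity theorem, an algebraic function near $y$ which vanishes on the formal completion of $Y$ at $y$ vanishes on this component, hence on $Z$.

The formal completion of $\per$ at $y$ is determined by the algebraic filtered connection $D_{\mathrm{dR}}(\mathcal{V}_p)$. By Theorem \ref{thm:known} \ref{item:RH}, $\iota$ carries it to the formal completion of the complex period map. Therefore the formal completion of $Y$ is carried to that of $W'\cap\pi^{-1}(Z)$ at a point above $y$, for a subvariety $W'\subset\check{X}$ with $\dim W'=\dim W$. By the previous paragraph, some analytic component of $W'\cap\pi^{-1}(Z)$ has Zariski dense image in $Z$. Its dimension is positive. The Ax--Schanuel theorem now shows that $Z$ lies in a weakly special subvariety different from $S$. Since $G$ is $\Q$-simple, such a subvariety is a point or lies in a strict special subvariety. This is a contradiction.
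\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{subsec:proof}
Suppose that $\Sigma$ is an integral subset which is Zariski dense in $Z$. After enlarging $F$ and $N$, we have $\Sigma\subset\mathscr{S}(\mathcal{O}_F[1/N])$ for the model in Theorem \ref{thm:known}. Whenever $\Sigma$ is divided into finitely many subsets, we may replace it by one of them which is still dense.

\medskip\noindent
\emph{Step 1: fixing the Galois representations.}
The representations $V_{y,2}$ for $y\in\Sigma$ are unramified outside $2N$, and are semisimple by Theorem \ref{thm:Tate}. By Faltings' lemma \cite[proof of Satz 5]{Fal}, such a representation is determined by its Frobenius traces at a fixed finite set of places prime to $2N$. These traces depend only on the reductions of $y$ at those places, so they take finitely many values. Hence we may assume that all $V_{y,2}$ are isomorphic. By Theorem \ref{thm:known} \ref{item:l-adic}, the Chebotarev theorem and semisimplicity, the isomorphism class of $V_{y,\ell}$ is then independent of $y\in\Sigma$ for every $\ell$. By a theorem of Serre (see \cite[Proposition 6.14]{LP}), after enlarging $F$ the groups $H_{y,\ell}$ are connected for all $\ell$.

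\medskip\noindent
\emph{Step 2: choice of a place.}
Let $m_\ell$ be the dimension of the subspace of $V_{y,\ell}$ fixed by a maximal torus of $H_{y,\ell}$. The elements of $H_{y,\ell}$ having the eigenvalue $1$ with multiplicity different from $m_\ell$ lie in a closed subvariety of smaller dimension. So the Frobenius elements have this eigenvalue with multiplicity $m_\ell$ at a set of places of density $1$. In particular, $m=m_\ell$ is independent of $\ell$. We choose such a place $v$, lying above a prime $p\nmid 2N$ and satisfying $F_v=\Q_p$.

We may assume that all points of $\Sigma$ have the same reduction at $v$, and we use the notation in Section \ref{subsec:period}. By Theorem \ref{thm:known} \ref{item:cris}, the eigenvalue $1$ of $\varphi$ has multiplicity $m$. By Lemma \ref{lem:orbits}, we may assume that the points $\Fil_y$ for $y\in\Sigma$ lie in a single $J$-orbit $O$. Lemma \ref{lem:AS}, applied to the closure of $O$, gives
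\begin{equation}\label{eq:large}
 \dim O>\dim S-\dim Z\ge cs.
\end{equation}

\medskip\noindent
\emph{Step 3: the dimension of the orbit.}
Fix $x\in\Sigma$. The functor $D_{\mathrm{cris}}$ at $v$ is a fiber functor on the representations of $H_{x,p}$, and over $\overline{\Q}_p$ it is isomorphic to the forgetful functor. Such an isomorphism identifies the Lie algebra $D$ with $V\otimes\overline{\Q}_p$. Under this identification, $\varphi$ lies in $H=H_{x,p}\otimes\overline{\Q}_p$, and $\Fil_x$ is split by a cocharacter $\mu$ of $H$. Take a maximal torus $T$ of $H$ containing the semisimple part $\varphi_{\mathrm{ss}}$ of $\varphi$. The spaces $D^T\subset D^{\varphi_{\mathrm{ss}}}$ both have dimension $m$. Hence $D^\varphi\subset D^T$, and
\[
 \dim O\le\dim D^T-\dim(D^T\cap\Fil_x^0).
\]

Write $D=\bigoplus_i\fg_i$ as the sum of its simple ideals. Let $\fh_i$ and $\mu_i$ be the projections of $\Lie H$ and $\mu$ to $\fg_i$. Exactly $s$ of the $\mu_i$ are non-zero, and they are minuscule. If $\mu_i=0$, then $\fg_i\subset\Fil^0_x$. Suppose that $\mu_i\ne0$. An element of $\fg_i^T$ commutes with the center of $\fh_i$. If it also commutes with every simple ideal of $\fh_i$ in which $\mu_i$ has a non-zero component, then it commutes with $\mu_i$, so it lies in $\Fil_x^0$. Therefore
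\[
 \dim O\le\sum_{\mu_i\ne0}z(\fh_i,\mu_i).
\]
By \eqref{eq:large}, there is an index $i$ with $z(\fh_i,\mu_i)>c$.

\medskip\noindent
\emph{Step 4: conclusion.}
By Proposition \ref{prop:Lie}, the centralizer of $\fg_i^{\fh_i}$ in $\fg_i$ contains no subalgebra of type $D_4$. In particular $\fg_i^{\fh_i}\ne0$. Theorem \ref{thm:Tate} \ref{item:inv} gives $\fg_i^{\fh_i}=\fg_i^{M_x}$. Hence $V^{M_x}\neq0$, and the projection of $\Lie M_x\otimes\overline{\Q}_p$ to $\fg_i$ contains no subalgebra of type $D_4$.

The group $\Gamma_\Q$ permutes the simple ideals of $V\otimes\overline{\Q}$ transitively. So every simple factor of $\Lie M_x\otimes\overline{\Q}$ has a Galois conjugate which embeds into $\fg_i$, and hence is not of type $D_n$ with $n\ge4$, $E_6$ or $E_7$. Since $M_x$ is the group of a Shimura datum, all its simple factors are of type $A$, $B$ or $C$. By Step 1 and Proposition \ref{prop:abelian}, $\Sigma$ lies on finitely many strict special subvarieties. As $Z$ is Hodge generic, $\Sigma$ cannot be dense in $Z$. This contradiction completes the proof.\qed

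\subsection{Example}\label{subsec:example}
Let $L\ne\Q$ be a totally real field, and $G_0$ an adjoint group of type $E_7$ over $L$ which is of Hermitian type at one real place and compact at the others. For $G=\Res_{L/\Q}G_0$, the variety $S$ is smooth and projective of dimension $27$. We fix a projective embedding of it over $\overline{\Q}$.

\begin{thm}
Let $1\le n\le11$, and let $Z\subset S$ be the intersection of $27-n$ general hypersurfaces over $\overline{\Q}$ of sufficiently large degrees. Then $Z(F)$ is finite for every number field $F$ over which $Z$ is defined.
\end{thm}

\begin{proof}
By Corollary \ref{cor:main}, it suffices to show that $Z$ meets each strict special subvariety in a finite set. There are infinitely many such subvarieties, so we argue with jets.

Let $P\to S_\C$ be the algebraic principal $G$-bundle with its flat connection. A point $u\in P$ above $y\in S$ gives a local period map $\per_u$ from a neighborhood of $y$ to $\check{X}$. It is a local isomorphism whose jets depend algebraically on $u$. Let $M'$ run through representatives of the finitely many conjugacy classes of connected semisimple subgroups of $G_\C$. Every local branch of a special subvariety at $y$ has the form $\per_u^{-1}(M'\cdot\per_u(y))$. For a strict one, its dimension is at most $16$ by the classification of holomorphic embeddings of symmetric domains \cite{Iha}. Thus all these branches belong to a family of smooth germs of dimension at most $16$, parametrized by a scheme $B$ of finite type, whose jets vary algebraically.

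Put $e=27-n\ge16$. For $m\le e$, consider the $k$-jets of $e$-tuples of functions on $(\C^m,0)$ which generate an ideal of colength greater than $k$ in the ring of $k$-jets. They form an algebraic set, which contains the jets of all tuples with a non-isolated common zero at $0$. Its codimension tends to infinity with $k$ \cite[Chapitre VII]{Tou}. Take $k$ such that this codimension exceeds $\dim B$ for all $1\le m\le16$. Forms of degree at least $k$ generate the $k$-jets at every point. Hence the tuples of such forms whose zero locus meets a germ of our family in positive dimension lie in a closed subvariety of smaller dimension in the space of all tuples. Its complement contains a dense open subset defined over $\overline{\Q}$ or, in any case, all $\overline{\Q}$-points outside the closure of the $\overline{\Q}$-points of that subvariety. This gives the claim.
\end{proof}

\end{document}
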